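\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}

\title{Dehn functions of surface bundles over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Dehn function of every surface bundle over a surface with fiber and base genera at least two and non-injective monodromy. It is quadratic, cubic or exponential, and the monodromy group decides which. We also produce exponential Dehn functions among Kodaira fibrations of every fiber genus $g\geq 3$, and among bundles whose monodromy is a quasi-isometric embedding.
\end{abstract}

\maketitle

\section{Introduction}

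Let $X$ be the total space of a surface bundle\footnote{Fibers and bases are closed, oriented, and of genus at least two. For functions on the positive integers, $f\preceq f'$ means that $f(n)\leq Cf'(Cn+C)+Cn+C$ for some $C$, and $\simeq$ is the associated equivalence relation.} with fiber $F$, base $B$ and monodromy $\rho\colon \pi_1(B)\to\Mod(F)$. Then $\pi_1(X)$ is the fiber product of $\pi_1(B)$ and the mapping class group of the once punctured fiber over $\Mod(F)$. All three of these groups are automatic, the last two by Mosher \cite{Mosher}, so they satisfy quadratic isoperimetric inequalities. How much of this is inherited by $\pi_1(X)$? In this note we determine the Dehn function $\delta_X$ of $\pi_1(X)$ whenever $\rho$ is not injective, and for a class of injective monodromies as well.

The linear case is understood: by Farb--Mosher \cite{FM} and Hamenst\"adt \cite{Ham}, $\pi_1(X)$ is hyperbolic exactly when $\rho$ is injective with convex cocompact image. The result closest to ours is due to Llosa Isenrich and Py \cite{LIP}, who showed that if $\pi_1(X)$ is a CAT(0) group, then $\rho$ is injective or has finite image. This rules out one source of quadratic isoperimetric inequalities, but not the inequality itself, and so leaves open whether the groups it excludes can be automatic or hierarchically hyperbolic. We show that they never are. On the complex side, Llosa Isenrich and Tessera \cite{LIT} raised the problem of finding the Dehn functions of K\"ahler groups, and gave linear, quadratic and exponential examples, along with one lying between $n^3$ and $n^6$. Our results solve this problem for Kodaira fibrations with non-injective monodromy.

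In the next section we give a lower bound for $\delta_X$ which requires only two loops in the base: both should preserve a subsurface of the fiber, one acting trivially on it and the other with infinite order (Theorem \ref{lower}). After passing to a finite cover, such loops yield a splitting of $\pi_1(X)$ and a sequence of short commutators, each of which needs many long corridors to be filled. Corridor estimates are classical; see \cite{BMS} and \cite[III.$\Gamma$.6]{BH}. Commutators of a similar shape were used by Bridson and Vogtmann \cite{BV} for $\operatorname{Aut}(F_3)$. The matching upper bounds come from Lemma \ref{upper}. We then apply the criterion to base changes, fiber sums and section sums (Corollaries \ref{kodaira}--\ref{vertical}).

Recall that a mapping class has a \emph{pseudo-Anosov component} if some power of it restricts to a pseudo-Anosov map of an invariant subsurface. If it has none, then some power of it is a multitwist, possibly trivial. Here are our main results:

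\begin{thm}\label{main}
Let $X$ be a genus $g\geq2$ surface bundle over a genus $h\geq 2$ surface, with non-injective monodromy $\rho$ and monodromy group $G$. Then

\noindent {\rm (i)} $\delta_X\simeq n^2$ if $G$ is finite,

\noindent {\rm (ii)} $\delta_X\simeq n^3$ if $G$ is infinite and no element of $G$ has a pseudo-Anosov component,

\noindent {\rm (iii)} $\delta_X\simeq 2^n$ if some element of $G$ has a pseudo-Anosov component.

\noindent All three cases occur for all $g$ and $h$, and only {\rm (iii)} occurs when the signature of $X$ is non-zero. Moreover, for each $h\geq2$ and all large $g$, there is a bundle with $\delta_X\simeq 2^n$ whose monodromy is a quasi-isometric embedding.
\end{thm}

We do not classify the Dehn functions arising from injective monodromies. For these we obtain the necessary condition in Corollary \ref{subcubic}, and the last assertion of the theorem shows that injectivity, even with undistorted image, gives no subexponential bound.

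\section{Estimates and constructions}

Throughout, we write $N=\pi_1(F)$, $\Gamma=\pi_1(B)$ and $\Pi=\pi_1(X)$, so that there is an extension
\[
1\longrightarrow N\longrightarrow \Pi\longrightarrow\Gamma\longrightarrow 1 .
\]
As $N$ has trivial center, the lifts of $\gamma\in\Gamma$ to $\Pi$ correspond, through conjugation, to the automorphisms of $N$ in the outer class $\rho(\gamma)$. Dehn functions are unchanged, up to $\simeq$, on passing to finite index subgroups, so we are free to pull the bundle back to finite covers of $B$.

All of our superquadratic lower bounds will be derived from the following lemma. Let $\Pi$ be an HNN extension of a finitely presented group $A$ over a subgroup $E$ with a finite generating set $S$. Present $\Pi$ by adding to a finite presentation of $A$, whose generators include $S$, a letter $t$ and relations $st=t\theta(s)$ for $s\in S$. The Bass--Serre tree $T$ has base vertex $v=A$ and base edge $e=E$. For $u\in E$, let
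\[
\|u\|_E=\lim_{m\to\infty}|u^m|_S/m
\]
denote the stable word length.

\begin{lem}\label{corridor}
Suppose that $u\in A$ acts trivially on $T$ and commutes with $k\in \Pi$. Let $w_u$ be a word for $u$ not involving $t$, and let $w_k$ be any word for $k$. If $g_1e,\dots,g_re$ are distinct edges of the geodesic $[v,kv]$, then
\[
\Area\big(w_uw_kw_u^{-1}w_k^{-1}\big)\ \geq\ \sum_{j=1}^r\|g_j^{-1}ug_j\|_E .
\]
\end{lem}

\begin{proof}
Put $u_j=g_j^{-1}ug_j$, which lies in $E$ because $u$ fixes $g_je$, and put $\tau_j=\|u_j\|_E$. Define
\[
f_j(y)=\inf_{m\in\Z}\big(d_S(u_j^m,y)+m\tau_j\big),\qquad y\in E .
\]
Since $|u_j^m|_S\geq |m|\tau_j$, the infimum is at least $-|y|_S$. The function $f_j$ is $1$-Lipschitz and satisfies $f_j(u_jy)=f_j(y)+\tau_j$.

In the Cayley $2$-complex of $\Pi$, the $t$-edges lying over $g_je$ are those which start at the points $g_jy$ with $y\in E$. Let $\epsilon_j=\pm1$ be the direction in which $[v,kv]$ crosses $g_je$. Define a real $1$-cochain $c$ by giving the $t$-edge at $g_jy$ the value $\epsilon_jf_j(y)$, and all other edges the value zero. A $2$-cell either has no $t$-edges, or has exactly two. In the latter case they start at points $z$ and $zs$ with $s\in S$, lie over the same edge of $T$, and are traversed in opposite directions. So $c$ has absolute value at most one on the boundary of each $2$-cell, and its value on any loop is a lower bound for the area of that loop.

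Let $\omega$ be the path from $1$ to $k$ spelled by $w_k$. Our loop consists of $u\omega$, the reverse of $\omega$, and two paths without $t$-edges, so $c$ takes the value $c(u\omega)-c(\omega)$ on it. Translation by $u$ sends the $t$-edge at $g_jy$ to the one at $g_ju_jy$, and thus adds $\epsilon_j\tau_j$ to its value. The algebraic number of times $\omega$ crosses $g_je$ is $\epsilon_j$. Hence $c(u\omega)-c(\omega)=\sum_j\tau_j$.
\end{proof}

For the upper bounds, fix standard generators of $N$, and lifts to $\Pi$ of standard generators of $\Gamma$. We call words in these two sets \emph{fiber words} and \emph{base words}. Let $M(n)$ be the largest word length in $N$ of an element $wxw^{-1}$, where $x$ is a generator of $N$ and $w$ is a base word of length at most $n$.

\begin{lem}\label{upper}
We have $\delta_X\preceq n^2M(n)$. In particular $\delta_X\preceq 2^n$ for every bundle $X$, and $\delta_X\preceq n^3$ if the monodromy group has a finite index subgroup consisting of multitwists about a fixed multicurve.
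\end{lem}

\begin{proof}
Present $\Pi$ by the relator of $N$, the relations describing conjugation of fiber letters by base letters and their inverses, and one relation equating the relator of $\Gamma$ to a fiber word.

A fiber letter can be moved to the left across a base word of length at most $n$ at a cost of $O(nM(n))$ relations, becoming a fiber word of length at most $M(n)$. Indeed, we cross one base letter at a time, and after each step we replace the resulting fiber word, of length $O(M(n))$, by a geodesic one. Since $N$ is hyperbolic, each step costs $O(M(n))$.

Given a null-homotopic word of length $n$, move all its fiber letters to the left in this way. The base word remaining on the right is trivial in $\Gamma$, so Dehn's algorithm reduces it to the empty word in at most $n$ steps without increasing its length. Each step creates a fiber word of bounded length at bounded cost, which we also move to the left. At a total cost of $O(n^2M(n))$ we arrive at a null-homotopic fiber word of length $O(nM(n))$, and this has area $O(nM(n))$. The first claim follows.

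Clearly $M(n)$ is at most exponential. In the multitwist case, pass to a finite cover so that the whole monodromy group consists of multitwists. Represent the Dehn twists by homeomorphisms supported in disjoint annuli missing the base point, and use their products to specify the lifts of the generators of $\Gamma$. A base word of length at most $n$ then acts as a product of these twists with exponents $O(n)$, so $M(n)=O(n)$.
\end{proof}

We can now give our criterion. By a \emph{subsurface} we mean a compact, connected, $\pi_1$-injective subsurface $Y\subset F$ with $\chi(Y)<0$, and we allow $Y=F$. Let $\Gamma_Y<\Gamma$ consist of the elements whose monodromy preserves $Y$ up to isotopy. Restriction gives a homomorphism
\[
\rho_Y\colon\Gamma_Y\longrightarrow\Mod(Y),
\]
where maps and isotopies of $Y$ are not required to fix the boundary pointwise. We make no assumption on the index of $\Gamma_Y$.

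\begin{thm}\label{lower}
Let $X$ be a surface bundle over a surface, and let $Y$ be a subsurface of the fiber for which $\rho_Y$ is not injective.

\noindent {\rm\textbf{(1)}} If the image of $\rho_Y$ contains an element with a pseudo-Anosov component, then $\delta_X\simeq 2^n$.

\noindent {\rm\textbf{(2)}} If the image of $\rho_Y$ is infinite, then $\delta_X\succeq n^3$.
\end{thm}

\begin{proof}
The group $\Mod(Y)$ is virtually torsion-free. So, after taking a power, we can choose $\phi_0\in\Gamma_Y$ such that $\rho_Y(\phi_0)$ is either pseudo-Anosov on an invariant subsurface, or a non-trivial multitwist. In case (1) we take it to be of the first kind.

We first arrange for two axes to cross. Fix a hyperbolic metric on $B$, and set $L=\ker\rho_Y$. No non-trivial power of $\phi_0$ lies in $L$. As the stabilizer in $\Gamma$ of an axis is cyclic, $\phi_0$ does not preserve the axis of any non-trivial element of $L$. It does normalize $L$, so $L$ is a non-elementary Fuchsian group. The pairs of fixed points of elements of such a group are dense among pairs of its limit points. We can therefore pick $\lambda,\kappa\in L$ with crossing axes.

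No element of $\Gamma$ takes the attracting fixed point of $\lambda$ to the repelling one, since by discreteness it would reverse the axis of $\lambda$ and have order two. It follows that the fixed points of $\lambda^m\phi_0\lambda^m$ converge to those of $\lambda$ as $m\to\infty$. Taking $m$ large, we obtain an element $\phi=\lambda^m\phi_0\lambda^m$ whose axis crosses that of $\kappa$, and which has $\rho_Y(\phi)=\rho_Y(\phi_0)$.

By Scott's theorem \cite{Scott}, $\kappa$ lifts to a simple closed geodesic in some finite cover of $B$. If this curve separates, it lifts to a non-separating one in a double cover which is non-trivial on both of its sides. We replace $B$ by the resulting cover, $X$ by the pull-back bundle, and $\phi$ by a positive power which lies in the new base group. Cutting along $\kappa$ now expresses $\Pi$ as an HNN extension as in Lemma \ref{corridor}, with edge group
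\[
E=N\rtimes\langle\tilde\kappa\rangle
\]
for any lift $\tilde\kappa$ of $\kappa$. The tree $T$ is dual to the preimage of the geodesic in the hyperbolic plane. The edge $e$ is dual to the axis of $\kappa$, and $N$ acts trivially on $T$.

The axis of $\phi$ crosses the lines dual to the edges $\phi^je$, $j\in\Z$, in order. A non-trivial element of $\Gamma$ preserves at most one line, so $\phi^n\kappa\phi^{-n}$ fixes the edge $\phi^ne$ and no other. The geodesic from $v$ to $\phi^n\kappa\phi^{-n}v$ therefore contains the segment from $v$ to $\phi^ne$. In particular, it contains the distinct edges
\begin{equation}\label{edges}
\phi e,\ \phi^2e,\ \dots,\ \phi^{n-1}e .
\end{equation}

Next we produce the commutators. Place the base point of $F$ in $Y$, and let $H=\pi_1(Y)<N$. Since $\phi$ and $\kappa$ preserve $Y$, they have lifts $\tilde\phi$ and $\tilde\kappa$ which normalize $H$. Since $\rho_Y(\kappa)=1$, the automorphism of $H$ induced by $\tilde\kappa$ is inner, and we may multiply $\tilde\kappa$ by an element of $H$ so that it centralizes $H$. Then
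\[
k_n=\tilde\phi^{\,n}\tilde\kappa\,\tilde\phi^{-n}
\]
centralizes $H$ for every $n$. Let $\alpha$ be an essential non-peripheral simple closed curve in $Y$, to be specified below, and let $x\in H$ be freely homotopic to it. The commutator of $x^n$ and $k_n$, spelled in the evident way, is a null-homotopic word $W_n$ of length $O(n)$. Lemma \ref{corridor} and \eqref{edges} give
\begin{equation}\label{area}
\Area(W_n)\ \geq\ n\sum_{j=1}^{n-1}\big\|\tilde\phi^{-j}x\,\tilde\phi^{\,j}\big\|_E .
\end{equation}

To bound the terms of this sum, note that $\rho(\kappa)$ preserves $\alpha$. Thus $E$ acts by isometries on the tree dual to the lifts of $\alpha$ to the universal cover of $F$. The translation length of $y\in N$ in this tree is the geometric intersection number $i(y,\alpha)$. For an isometric action of a finitely generated group, translation length is at most a constant times stable word length. So there is a constant $c>0$, independent of $j$, with
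\begin{equation}\label{inter}
\big\|\tilde\phi^{-j}x\,\tilde\phi^{\,j}\big\|_E\ \geq\ c\; i\big(\rho_Y(\phi)^{-j}(\alpha),\alpha\big).
\end{equation}

If $\rho_Y(\phi)$ is pseudo-Anosov on a subsurface, choose $\alpha$ essential and non-peripheral in that subsurface. The right side of \eqref{inter} then grows exponentially in $j$ \cite[Chapter 14]{Primer}, and \eqref{area} shows that $\delta_X\succeq2^n$. Together with Lemma \ref{upper}, this proves (1).

If $\rho_Y(\phi)=\prod t_{c_l}^{m_l}$ is a non-trivial multitwist, with all $m_l\neq0$, choose $\alpha$ with $i(\alpha,c_1)>0$. By \cite[Lemma 4.2]{Ivanov}, whatever the signs of the $m_l$,
\[
i\big(\rho_Y(\phi)^{-j}(\alpha),\alpha\big)\ \geq\ \sum_l\big(j|m_l|-2\big)\,i(\alpha,c_l)^2\ \geq\ j-2\qquad(j\geq2).
\]
The right side of \eqref{area} is then bounded below by a positive multiple of $n^3$ for large $n$. This proves (2).
\end{proof}

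\begin{example}[Elementary bundles]\label{blocks}
Given $g,h\geq2$ and $f\in\Mod(F)$, let $X_f$ be the bundle whose monodromy sends one standard generator of $\Gamma$ to $f$ and all others to the identity. This monodromy is never injective. For $f=1$ we get the product, with quadratic Dehn function. For $f=t_a^m$, with $a$ non-separating and $m\geq 1$, we get the bundles $Q_m$ of \cite{Baykur}, which generalize the Kodaira--Thurston manifold. By Lemma \ref{upper} and Theorem \ref{lower}, their Dehn functions are exactly cubic. For $f=t_at_b^{-1}$, where $a$ and $b$ meet once, $f$ is pseudo-Anosov on a one-holed torus, and the Dehn function is exponential.
\end{example}

\begin{proof}[Proof of Theorem \ref{main}]
In case (i), $\Pi$ has a finite index subgroup which is a product of two hyperbolic surface groups, so $\delta_X\simeq n^2$. Case (iii) is part (1) of Theorem \ref{lower} with $Y=F$.

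In case (ii), part (2) of that theorem gives the lower bound. For the upper bound, let $G_0<G$ be the finite index subgroup acting trivially on $H_1(F;\Z/3)$. By Ivanov's structure theory \cite[Chapter 7]{Ivanov}, there is a multicurve such that $G_0$ preserves each of its components and each complementary piece, and the group induced on a piece is either trivial or contains a pseudo-Anosov element. Our hypothesis excludes the second alternative. So $G_0$ consists of multitwists about this multicurve, and Lemma \ref{upper} applies.

Example \ref{blocks} realizes all three cases. In cases (i) and (ii) we have seen that $G$ is virtually abelian, and a surface bundle with amenable monodromy group has signature zero by Morita \cite{Morita}. The final assertion is Corollary \ref{vertical} below, whose proof uses only Theorem \ref{lower}.
\end{proof}

Since Theorem \ref{lower} applies to every subsurface, it also constrains injective monodromies. The case $Y=F$ of the next corollary extends the theorem of Llosa Isenrich and Py.

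\begin{cor}\label{subcubic}
If $\delta_X(n)=o(n^3)$, then for every subsurface $Y$ of the fiber, $\rho_Y$ is injective or has finite image. This holds in particular if $\pi_1(X)$ is CAT(0), automatic, or hierarchically hyperbolic. For a bundle with non-injective monodromy, each of these three properties is equivalent to finiteness of the monodromy group.
\end{cor}

\begin{proof}
The first statement is part (2) of Theorem \ref{lower}. Groups in the three classes satisfy quadratic isoperimetric inequalities \cite{BH,Epstein,BHS}. Conversely, suppose that the monodromy group is finite. By Nielsen realization \cite{Kerckhoff} it preserves a hyperbolic metric on $F$, so $\pi_1(X)$ acts properly and cocompactly on $\mathbb H^2\times\mathbb H^2$, preserving the factors. This action makes it CAT(0) and hierarchically hyperbolic. It is automatic because it is virtually a product of hyperbolic groups \cite{Epstein}.
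\end{proof}

We now turn to constructions, starting with holomorphic ones. A \emph{Kodaira fibration} is a holomorphic surface bundle over a curve which is not isotrivial.

\begin{cor}\label{kodaira}
Every Kodaira fibration with non-injective monodromy has exponential Dehn function. This applies to the pull-back of any Kodaira fibration along a ramified covering of its base. Hence for every $g\geq3$ there are aspherical projective surfaces, fibered in smooth genus $g$ curves, with exponential Dehn function.
\end{cor}

\begin{proof}
Kodaira fibrations have positive signature \cite[V.14]{BHPV}, so Theorem \ref{main} gives the first claim.

Let $B'\to B$ be a ramified covering of degree $d$. The image of $\pi_1(B')$ has finite index in $\pi_1(B)$. If the map were injective on fundamental groups, it would be homotopic to an unramified covering of degree $d$, which the Riemann--Hurwitz formula forbids. So the monodromy of the pull-back has non-trivial kernel. Lastly, Kodaira fibrations exist in every fiber genus $g\geq3$, as the moduli space of genus $g$ curves contains complete curves \cite[Chapter 2]{HM}.
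\end{proof}

The remaining two constructions are horizontal and vertical stabilizations in the terminology of \cite{Baykur}, that is, fiber sums and section sums with elementary bundles.

\begin{cor}\label{horizontal}
The fiber sum of a surface bundle of non-zero signature with a product bundle over a surface of positive genus has exponential Dehn function. In particular, for all $g\geq3$ and $h\geq10$ there is a genus $g$ bundle over a genus $h$ surface with signature $4$ and exponential Dehn function.
\end{cor}

\begin{proof}
The signature is unchanged by Novikov additivity, and the loops in the added handles have trivial monodromy, so Theorem \ref{main} applies. For the second claim, start with the genus $g$ bundles of signature $4$ over a genus $9$ surface constructed in \cite{EKKOS}.
\end{proof}

A section sum, on the other hand, can conceal the kernel needed in Theorem \ref{lower} inside a subsurface.

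\begin{cor}\label{vertical}
For every $h\geq2$ and all sufficiently large $g$, there is a genus $g$ bundle over a genus $h$ surface with exponential Dehn function, whose monodromy is injective and a quasi-isometric embedding.
\end{cor}

\begin{proof}
We use two embedding theorems. Crisp and Wiest \cite{CW} give an injective homomorphism $\iota$ from $\Gamma$ to a right-angled Artin group $R$ which is a quasi-isometric embedding. Clay, Leininger and Mangahas \cite{CLM} prove the following. Let $f_0,\dots,f_r\in\Mod(F)$ be supported on, and pseudo-Anosov on, subsurfaces $Y_0,\dots,Y_r$, any two of which are disjoint or overlap (intersect essentially without being nested). Then sufficiently high powers of the $f_i$ define an injective, quasi-isometric embedding of the right-angled Artin group in which two generators commute exactly when their subsurfaces are disjoint.

Take an annulus for each of the $r$ standard generators of $R$, and plumb two annuli together once whenever the corresponding generators do not commute. Add a handle to each annulus away from the plumbing squares, and call the resulting subsurfaces $Y_1,\dots,Y_r$. Embed their union $\pi_1$-injectively in a surface $Z$ with one boundary component. For any $g$ larger than the genus of $Z$, the closed genus $g$ surface $F$ contains $Z$ together with a disjoint one-holed torus $Y_0$. The theorem just quoted gives an injective, quasi-isometric embedding
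\[
\psi\colon R\times\Z\longrightarrow\Mod(F),
\]
where $R$ is supported on $Z$ and the generator of $\Z$ is pseudo-Anosov on $Y_0$.

Choose a surjection $\chi\colon\Gamma\to\Z$ and set $\rho=\psi\circ(\iota,\chi)$. Since $\iota$ is injective and a quasi-isometric embedding, so is $\rho$. Its image preserves $Y_0$. The homomorphism $\rho_{Y_0}$ is trivial on $\ker\chi$, and its image contains a pseudo-Anosov element. By part (1) of Theorem \ref{lower}, the bundle with monodromy $\rho$ has exponential Dehn function.
\end{proof}

\begin{rk}
Theorem \ref{lower} gives no information when every non-trivial element of $\Gamma$ has pseudo-Anosov monodromy, as for the atoroidal bundles of Kent and Leininger \cite{KL}. More generally, we do not know which Dehn functions can occur when every $\rho_Y$ is injective or has finite image.
\end{rk}

\end{document}
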